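\documentclass[a4paper]{amsart}
\usepackage[plain]{fullpage}
\usepackage{amsmath,amssymb}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\Sm}{\mathrm{Sm}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\hgt}{ht}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{reduction}[theorem]{Reduction}
\numberwithin{equation}{section}

\title{Zariski-local effacement over an arbitrary base}
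\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Bloch--Ogus--Gabber effacement theorem holds Zariski-locally on smooth schemes over an arbitrary base, without transfers. It applies to every $\AA^1$-invariant cohomology theory with Nisnevich descent, to the higher homotopy groups of motivic spaces, and to $K$-theory, syntomic cohomology and motivic cohomology. For the proof, we compare two embeddings of a quasi-finite support into the projective line.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Background}
Over a field, a cohomology class on a smooth variety which vanishes generically also vanishes Zariski-locally. This is the first case of the \emph{effacement theorem} of Quillen \cite{Qui}, Bloch--Ogus \cite{BO} and Gabber \cite{Gab}, which implies the exactness of Gersten complexes. In Gabber's approach, axiomatized in \cite{CTHK}, it is a consequence of Nisnevich excision and a weak form of homotopy invariance. For a smooth scheme $X$ over a base $S$, the corresponding property reads as follows:
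\medskip
\begin{center}
\begin{minipage}{0.85\textwidth}
\it
A class supported in fibrewise codimension $c\geq 1$ becomes trivial, Zariski-locally on $X$, after enlarging its support to a closed subset of fibrewise codimension $c-1$.
\end{minipage}
\end{center}
\medskip

There are two main lines of results on this problem. The first one uses transfers. Gillet and Levine \cite{GL} treated $K$-theory over a discrete valuation ring, and Geisser \cite{Gei} adapted their method to higher Chow groups. Druzhinin, Kolderup and {\O}stv{\ae}r \cite{DKO} used framed transfers to treat, over a general base, the theories represented in the $\PP^1$-stable $\AA^1$-homotopy category. Related moving lemmas are due to Panin \cite{Pan}.

The second line needs no transfers, but it is only Nisnevich-local. Schmidt and Strunk proved a Nisnevich-local form of Gabber's presentation lemma over a henselian discrete valuation ring with infinite residue field \cite[Thm.~2.1]{SS18}. From it they derived a Bloch--Ogus theorem for henselian local rings \cite{SS23}. This was extended to more general bases and theories in \cite{DHKY}, \cite{DKY} and \cite{BK}. The Nisnevich localization serves to make the support \emph{finite} over the base of a relative curve, and Zariski-locally this cannot be achieved (see Example~\ref{ex:notfinite}). To our knowledge, the Zariski-local statement has remained open for theories without transfers, even for $\AA^1$-invariant theories over a discrete valuation ring.

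\subsection*{Aim and results}
We prove the Zariski-local statement over every base, with no condition on the residue fields. We call a presheaf of spectra on smooth $S$-schemes \emph{admissible} if it satisfies Nisnevich excision, does not distinguish the sections $0$ and $\infty$ of $\PP^1$, and has a continuity property (see Definition~\ref{def:admissible}). Every $\AA^1$-invariant Nisnevich sheaf of spectra is admissible. So are algebraic $K$-theory, syntomic cohomology with finite coefficients and the motivic cohomology of Elmanto--Morrow and Bouis, which are not $\AA^1$-invariant. Our main theorem is the following (cf.\ Theorem~\ref{thm:effacement} and Corollary~\ref{cor:injective}).

\begin{introtheorem}\label{intro:main}
Let $X$ be a smooth scheme over a scheme $S$ and let $x\in X$ be a point over $s\in S$. Let $Z\subseteq X$ be a finitely presented closed subscheme such that $Z_s$ has codimension at least $c\geq 1$ in $X_s$. Then, Zariski-locally around $x$, there is a closed subset $W\supseteq Z$ of fibrewise codimension at least $c-1$ such that
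\[
E^i_Z(X)\longrightarrow E^i_W(\OO_{X,x})
\]
is zero for every admissible theory $E$ and every $i$. In particular, the map $E^i(\OO_{X,x})\to E^i(\OO_{X,\eta})$ is injective, where $\eta$ is the generic point of $X_s$ specializing to $x$.
\end{introtheorem}

The argument needs only one delooping. It therefore also applies to the homotopy groups $\pi_n$, $n\geq1$, of any pointed motivic space over $S$ (cf.\ Corollary~\ref{cor:moving}). Over a discrete valuation ring, we obtain the theorem of Gillet and Levine for all admissible theories, and with it the Zariski form of the theorem of \cite{SS23} (cf.\ Theorem~\ref{thm:gersten}).

\begin{introtheorem}\label{intro:gersten}
Let $X$ be smooth over a discrete valuation ring, let $A$ be its local ring at a point of the special fibre and let $K$ be the fraction field of $A$. For an admissible theory $E$, the Gersten complex
\[
0\to E^i(A)\to E^i(K)\to\bigoplus_{\hgt y=1}E^{i+1}_y(A_y)\to\bigoplus_{\hgt y=2}E^{i+2}_y(A_y)\to\cdots
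\]
is exact, except possibly at $E^i(A)$ and in height one. It is exact everywhere if $E^*(A_\eta)\to E^*(K)$ is injective for the discrete valuation ring $A_\eta$ at the generic point of the special fibre.
\end{introtheorem}

For the proof, we do not try to make the support finite. A quasi-finite support can be placed in the projective line, but the class is then undefined along a closed subset $D$ of its closure. We embed the support a second time, so that it avoids the zero section and so that the two embeddings agree to high order along $D$. The two resulting classes have the same residue along $D$. Their difference extends to the whole projective line, where Gabber's argument applies. This is carried out in Section~\ref{sec:curves}.

The result has two limitations. We do not know whether the continuity axiom can be dropped for theories that are not $\AA^1$-invariant. Moreover, taking the difference requires a group structure, so we prove nothing about the pointed set $\pi_0$ of an unstable theory. For torsors under reductive groups, see \cite{Liu}.

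\section{Preliminaries}\label{sec:prelim}

\noindent
Our statements are local on the base, so we assume that $S$ is affine. It need not be noetherian. Let $\Sm_S$ be the category of smooth separated $S$-schemes of finite presentation. Closed subsets used as supports are always constructible, that is, they have quasi-compact complement.

\subsection*{Cohomology with supports}
Let $F$ be a presheaf of pointed spaces on $\Sm_S$. For a closed subset $Z\subseteq X$, let $F_Z(X)$ be the homotopy fibre of $F(X)\to F(X\setminus Z)$ and put $F_n(X,Z):=\pi_nF_Z(X)$. For $n\geq1$ this is a group, which we write multiplicatively. Closed subsets $D\subseteq Z\subseteq X$ give a fibre sequence $F_D(X)\to F_Z(X)\to F_{Z\setminus D}(X\setminus D)$, and hence an exact sequence
\begin{equation}\label{eq:localization}
F_n(X,Z)\longrightarrow F_n(X\setminus D,Z\setminus D)\xrightarrow{\ \partial\ }F_{n-1}(X,D).
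\end{equation}
Two classes with the same image under $\partial$ differ by a class coming from $F_n(X,Z)$. This also holds for $n=1$, where the last term is only a pointed set.

For a class $\beta\in F_n(\AA^1_T,\AA^1_W)$ and a function $g$ on $T$, we denote by $\beta(g)\in F_n(T,W)$ the pullback along the section given by $g$. We use the same notation for sections of $\PP^1_T$.

\begin{defi}\label{def:admissible}
The presheaf $F$ is \emph{admissible} if it satisfies the following axioms.
\begin{itemize}
\item[(N)] The space $F(\emptyset)$ is contractible. If $p\colon X'\to X$ is \'etale and restricts to an isomorphism $p^{-1}(Z)\to Z$ of reduced schemes, then $F_Z(X)\to F_{p^{-1}(Z)}(X')$ is an equivalence.
\item[(P)] For $T$ affine, $W\subseteq T$ closed, $n\geq1$ and $\gamma\in F_n(\PP^1_T,\PP^1_W)$, we have $\gamma(0)=\gamma(\infty)$.
\item[(C)] For $T$ affine, $f\in\OO(T)$, $W\subseteq V(f)$ closed, $n\geq 0$ and $\beta\in F_n(\AA^1_T,\AA^1_W)$, we have $\beta(f^e)=\beta(0)$ for all $e\gg0$.
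\end{itemize}
A presheaf of spectra $E$ is \emph{admissible} if $\Omega^\infty(E[m])$ is admissible for every integer $m$. In this case we write $E^i_Z(X):=\pi_{-i}E_Z(X)$.
\end{defi}

Axioms (N) and (P) are versions of the axioms of \cite{CTHK}. We have $E^i_Z(X)=F_1(X,Z)$ for $F=\Omega^\infty(E[i+1])$. Hence a statement about $F_n$ for $n\geq1$ gives a statement about $E^i$ for all $i$.

\begin{remark}\label{rem:limits}
Let $A$ be a local ring of a scheme $X\in\Sm_S$. Every object of $\Sm_A$ spreads out over the small affine neighbourhoods of the corresponding point of $X$, and we extend $F$ to $\Sm_A$ by the filtered colimit. Morphisms, supports, classes and equalities between classes all descend to a finite stage. So the extension of an admissible presheaf is admissible.
\end{remark}

\subsection*{Examples}
The rest of this section is not used in the proofs of the general theorems.

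\begin{example}\label{ex:invariant}
An $\AA^1$-invariant Nisnevich sheaf of pointed spaces or of spectra is admissible. Indeed, $\beta(g)$ does not depend on $g$, which gives (C). Applying this to the affine lines $\PP^1\setminus\infty$ and $\PP^1\setminus 0$ gives $\gamma(0)=\gamma(1)=\gamma(\infty)$.
\end{example}

For other theories we check (C) by a rescaling argument due to Vorst \cite{Vor}. For a ring $B$ and $f\in B$, put
\[
B^\sharp:=\colim\bigl(B[\lambda]\xrightarrow{\lambda\mapsto f\lambda}B[\lambda]\xrightarrow{\lambda\mapsto f\lambda}\cdots\bigr)=B\oplus\lambda B_f[\lambda].
\]
The map $B\to B^\sharp$ is flat and is an isomorphism modulo every power of $f$. It has the retraction $\lambda\mapsto0$, which is part of the Milnor square $B^\sharp=B\times_{B_f}B_f[\lambda]$. Recall that a presheaf is \emph{finitary} if it takes cofiltered limits with affine transition maps to colimits.

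\begin{lemma}\label{lem:criterion}
Let $E$ be a finitary Nisnevich sheaf of spectra on quasi-compact quasi-separated schemes. Suppose that
\begin{equation}\label{eq:sharp}
E_{V(f)}(B)\longrightarrow E_{V(f)}(B^\sharp)
\end{equation}
is an equivalence for all $B$ and $f$. Then the restriction of $E$ to $\Sm_S$ satisfies {\rm(C)}.
\end{lemma}

\begin{proof}
Let $T=\Spec(B)$ and $W\subseteq V(f)$. Cover $T\setminus W$ by finitely many principal open subsets. Applying \eqref{eq:sharp} to $T$, to these subsets and to their intersections shows that $E_W(B)\to E_W(B^\sharp)$ is an equivalence. As $E$ is finitary, a class $\beta$ on $(\AA^1_T,\AA^1_W)$ therefore becomes a pullback from $(T,W)$ after the substitution $\lambda\mapsto f^e\lambda$, for all $e\gg0$. Now evaluate at $\lambda=1$ and $\lambda=0$.
\end{proof}

The map \eqref{eq:sharp} is an equivalence if $E$ satisfies formal glueing along flat maps. Because of the retraction, it is also an equivalence if $E$ satisfies Milnor excision.

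\begin{proposition}\label{prop:examples}
The following theories are admissible over every base:
\begin{enumerate}
\item non-connective algebraic $K$-theory,
\item the syntomic cohomology $\ZZ/p^r(j)^{\rm syn}$ of Bhatt--Lurie \cite{BL},
\item the motivic cohomology $\ZZ(j)^{\rm mot}$ of Elmanto--Morrow \cite{EM} and Bouis \cite{Bou1}.
\end{enumerate}
\end{proposition}

\begin{proof}
Each of them is a finitary Nisnevich sheaf satisfying the projective bundle formula, see \cite[\S\S7, 10]{TT}, \cite[\S\S8.4, 9.1]{BL} and \cite{Bou1,Bou2}. The formula gives (P), since $\OO(1)$ is trivial along both sections. It remains to check that \eqref{eq:sharp} is an equivalence. For $K$-theory this is the excision theorem \cite[Thm.~7.1]{TT}.

By definition, $\ZZ/p^r(j)^{\rm syn}(B)$ is the fibre product of the syntomic cohomology of the $p$-completion $\widehat B$ and the \'etale cohomology of $B[1/p]$, over the \'etale cohomology of $\widehat B[1/p]$. As functors of $B$, the last two terms are finitary arc-sheaves, and so they satisfy formal glueing \cite[\S\S5, 6]{BM}. Through the Nygaard filtration, the first term is obtained by limits and extensions from shifts of the $p$-completed exterior powers $\bigwedge^iL_{B/\ZZ}$ of the cotangent complex \cite[\S\S5.5, 7.4]{BL}. For $B\mapsto\bigwedge^iL_{B/\ZZ}$ the map \eqref{eq:sharp} is an equivalence, because $f$ acts invertibly on $B^\sharp/B$ and on $L_{B^\sharp/B}$. This proves (2).

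Rationally, a shift of $\ZZ(j)^{\rm mot}$ is a natural direct summand of $K$-theory. Modulo a prime $p$, there is a fibre sequence
\[
\ZZ/p(j)^{\rm mot}\longrightarrow\ZZ/p(j)^{\rm syn}\longrightarrow G:=L_{\rm cdh}\,\tau^{>j}\ZZ/p(j)^{\rm syn},
\]
see \cite{Bou1} and \cite{BEM}. It thus suffices to show that the finitary cdh sheaf $G$ satisfies Milnor excision. By \cite[Thm.~3.3.4]{EHIK}, this need only be checked on the squares $V=V/\mathfrak p\times_{\kappa(\mathfrak p)}V_{\mathfrak p}$, where $\mathfrak p$ is a prime of a henselian valuation ring $V$. On these four rings $G$ agrees with $\tau^{>j}\ZZ/p(j)^{\rm syn}$. This functor takes surjections of henselian local rings to equivalences: in residue characteristic $p$ by \cite[Thm.~5.2]{AMMN}, and otherwise because it is a truncation of \'etale cohomology. So $G$ inverts both $V\to V/\mathfrak p$ and $V_{\mathfrak p}\to\kappa(\mathfrak p)$, which proves (3).
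\end{proof}

\section{Quasi-finite supports on relative curves}\label{sec:curves}

\noindent
In this section we fix an admissible presheaf $F$, an integer $n\geq1$, a local ring $(A,\mm,\kappa)$ of a smooth $S$-scheme and a closed subset $W\subseteq\Spec(A)$. We prove the following theorem.

\begin{theorem}\label{thm:curve}
Let $C$ be a smooth affine $A$-scheme of relative dimension one with a section $\delta$. Let $Y\subseteq C$ be a closed subset which is quasi-finite over $A$ and lies over $W$. Then the homomorphism
\[
\delta^*\colon F_n(C,Y)\longrightarrow F_n(\Spec(A),W)
\]
is trivial.
\end{theorem}

In Gabber's argument the support is finite over $A$. The next example shows that shrinking does not reduce us to that case.

\begin{example}\label{ex:notfinite}
Let $A=\ZZ_{(5)}$, let $C=\Spec A[\tau,(\tau-3)^{-1}]$ and let $\delta$ be the section $\tau=2$. The subscheme $Y=V(\tau^2+1)$ is the spectrum of the localization of $\ZZ[i]$ at one of the two primes over $5$. It is not finite over $A$, and every Zariski neighbourhood of $\delta$ contains all of it.
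\end{example}

\subsection*{Outline of the proof of Theorem~\ref{thm:curve}}
In Lemma~\ref{lem:embed} we replace $(C,Y)$ by a pair $(\PP^1_A\setminus D,\bar Y\setminus D)$ with $\bar Y$ finite over $A$. Lemma~\ref{lem:second} provides polynomials $\varphi_e$ which embed $\bar Y$ away from the zero section and fix $D$. By Lemma~\ref{lem:residue}, they act trivially on any given class supported in $D$ once $e$ is large. The theorem then follows from \eqref{eq:localization} and axiom (P).

\subsection*{Passing to the projective line}
The following lemma uses the standard argument behind the local structure of unramified morphisms.

\begin{lemma}\label{lem:embed}
In the situation of Theorem~\ref{thm:curve}, suppose that $y:=\delta(\mm)$ lies in $Y$. Then there are closed subsets $D\subseteq\bar Y\subseteq\PP^1_W$, with $\bar Y$ disjoint from the section $\infty$ and $D$ disjoint from the section $0$, a quasi-compact open neighbourhood $C'\subseteq C$ of $\delta$, and an \'etale $A$-morphism $p\colon C'\to\PP^1_A\setminus D$ such that
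\begin{enumerate}
\item $p\circ\delta$ is the zero section, and
\item $p^{-1}(\bar Y\setminus D)=Y\cap C'$, and $p$ maps this subset isomorphically onto $\bar Y\setminus D$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $A$ is local, every open neighbourhood of $y$ contains $\delta$. Give $W$ and $Y\subseteq C_W$ finitely presented scheme structures. By Zariski's main theorem, $Y$ is open in $\Spec(B)$ for a finite $\OO(W)$-algebra $B$. By noetherian approximation, we may take $B$ finitely presented. The point $y$ corresponds to a maximal ideal $\nn$ of $B$ with residue field $\kappa$.

Choose $t\in\OO_{C,y}$ restricting to a uniformizer on the closed fibre of $C$. By the Chinese remainder theorem, there is $b\in B$ with $b\equiv t$ modulo $\nn^2$ and $b\equiv1$ modulo all other maximal ideals. Lift $b$ to an element $p\in\OO_{C,y}$ with $p\equiv t$ modulo $\mm_y^2$. Then subtract $\delta^*p\in\mm$ from both $p$ and $b$. Now $p$ vanishes along $\delta$ and is still a uniformizer on the closed fibre. After shrinking $C$ around $y$, it defines an \'etale morphism $p\colon C\to\AA^1_A$. This replaces $Y$ by a smaller open subset of $\Spec(B)$.

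Let $B'\subseteq B$ be the $A$-subalgebra generated by $b$ and put $\bar Y:=\Spec(B')\subseteq\AA^1_W$. It is finite over $A$, hence closed in $\PP^1_W$. It is the image of $\Spec(B)$, hence constructible. The only prime of $B$ over $\nn':=(\mm,b)\subseteq B'$ is $\nn$. So $B_{\nn'}=B_\nn$ is finite over $B'_{\nn'}$. Since $\nn'B_\nn=\nn B_\nn$ and the residue fields agree, Nakayama's lemma gives $B'_{\nn'}=B_{\nn'}$. Moreover, the image of $\Spec(B)\setminus Y$ in $\bar Y$ is closed and does not contain $\nn'$. Hence there is $g\in B'\setminus\nn'$ with $B'_g=B_g$ and $\Spec(B_g)\subseteq Y$.

Put $D:=V(g)\subseteq\bar Y$. It misses the closed point of the zero section, and so it misses the whole section. Remove $p^{-1}(D)$ from $C$. Then $Y$ maps isomorphically onto $\bar Y\setminus D$. It is a section of the \'etale morphism $p^{-1}(\bar Y\setminus D)\to\bar Y\setminus D$, and so it is open in the source. We obtain $C'$ by removing the closed subset $p^{-1}(\bar Y\setminus D)\setminus Y$.
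\end{proof}

\begin{reduction}\label{red:line}
If $y\notin Y$, then $\delta$ misses $Y$ and Theorem~\ref{thm:curve} is clear. Otherwise, by Lemma~\ref{lem:embed} and (N), it suffices to show that
\begin{equation}\label{eq:goal}
\alpha(0)=1\ \text{ in }F_n(\Spec(A),W)\qquad\text{for all }\alpha\in F_n(\PP^1_A\setminus D,\bar Y\setminus D).
\end{equation}
Let $\tau$ be the coordinate of $\AA^1_A$. The endomorphism $\tau\mapsto\tau^2/(\tau-1)$ of $\PP^1_A$ fixes $0$ and sends both $1$ and $\infty$ to $\infty$. Pulling back $\bar Y$, $D$ and $\alpha$ along it does not change $\alpha(0)$. We may therefore assume that $\bar Y$ misses the sections $1$ and $\infty$, and that $D$ misses the section $0$.
\end{reduction}

\subsection*{The second embedding}
We keep the assumptions of Reduction~\ref{red:line} and give $\bar Y$ its reduced structure. It is proper and affine over $A$, hence finite. Let $o$ be the origin of the closed fibre of $\AA^1_A$. As $o\notin D$, we can choose $f\in A[\tau]$ such that
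\begin{itemize}
\item $f\equiv1$ modulo $(\mm,\tau^2)$, and
\item $f$ vanishes on $D$ and at all closed points of $\bar Y$ other than $o$.
\end{itemize}
For $e\geq2$, consider the $A$-morphism
\[
\varphi_e:=\tau+f(\tau)^e\colon\AA^1_A\longrightarrow\AA^1_A\subseteq\PP^1_A.
\]

\begin{lemma}\label{lem:second}
The restriction of $\varphi_e$ to $\bar Y$ is a closed embedding which is the identity on $D$. Its image $\bar Y_e$ is closed in $\PP^1_W$ and misses the sections $0$ and $\infty$. There is a quasi-compact open neighbourhood $N_e\subseteq\AA^1_A$ of $\bar Y$ on which $\varphi_e$ is \'etale and such that
\[
N_e\cap\varphi_e^{-1}(\bar Y_e)=\bar Y\qquad\text{and}\qquad N_e\cap\varphi_e^{-1}(D)=D.
\]
\end{lemma}

\begin{proof}
We have $\varphi_e\equiv1+\tau$ modulo $(\mm,\tau^2)$ and $\varphi_e\equiv\tau$ modulo $f^2$. So the derivative of $\varphi_e$ equals $1$ at every closed point of $\bar Y$, and $\varphi_e$ is \'etale along $\bar Y$. Further, $\varphi_e$ sends $o$ to the rational point $1$ of the closed fibre, which is not in $\bar Y$. It fixes $D$, and it fixes the other closed points of $\bar Y$ together with their residue fields. Thus, on the finite $\kappa$-scheme $\bar Y\otimes_A\kappa$, the map $\varphi_e$ is injective, unramified and trivial on residue fields. It is therefore a closed embedding there, and by Nakayama's lemma also on $\bar Y$.

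The image $\bar Y_e$ is constructible and finite over $A$. None of its closed points lies on the section $0$ or $\infty$, so it misses both. Finally, let $N\subseteq\AA^1_A$ be the locus where the derivative of $\varphi_e$ is invertible. Then $\bar Y$ is a section of the \'etale morphism $N\cap\varphi_e^{-1}(\bar Y_e)\to\bar Y_e$, and so it is open in the source. Let $N_e$ be obtained from $N$ by removing the rest of the source. The last equality holds because $\varphi_e$ is injective on $\bar Y$ and fixes $D$.
\end{proof}

Let $j_e\colon N_e\hookrightarrow\PP^1_A$ be the inclusion. By (N), we have two bijections
\[
j_e^*,\ \varphi_e^*\colon F_{n-1}(\PP^1_A,D)\longrightarrow F_{n-1}(N_e,D).
\]
Their comparison is the only place where (C) is used. A substitution that is close to a given map along a singular locus serves a similar purpose, for rational functions, in \cite{Ban}.

\begin{lemma}\label{lem:residue}
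For every $\beta\in F_{n-1}(\PP^1_A,D)$, we have $\varphi_e^*\beta=j_e^*\beta$ for all $e\gg0$.
\end{lemma}

\begin{proof}
Put $T:=\AA^1_A$ and consider the morphism $\Phi\colon\AA^1_T\to T$ given by $\Phi(\tau,\lambda)=\tau+\lambda f(\tau)^2$. By Taylor expansion,
\[
f\circ\Phi=f\cdot h\qquad\text{with }h\in1+\lambda f\cdot A[\tau,\lambda].
\]
Let $M\subseteq\AA^1_T$ be the locus where $h$ is invertible. It contains $V(f)\times\AA^1$ and the section $\lambda=0$. A point of $M$ which maps into $D\subseteq V(f)$ satisfies $f=0$, and on $V(f)\times\AA^1$ the map $\Phi$ is the projection. Hence $M\cap\Phi^{-1}(D)=\AA^1_D$. By (N), the class $\Phi^*\beta\in F_{n-1}(M,\AA^1_D)$ extends uniquely to a class $\tilde\beta\in F_{n-1}(\AA^1_T,\AA^1_D)$.

By construction, $\tilde\beta(0)=\beta|_T$. Since $\Phi(\tau,f^{e-2})=\varphi_e(\tau)$, the classes $\tilde\beta(f^{e-2})$ and $\varphi_e^*\beta$ agree on an open neighbourhood of $D$. By (N), they agree on $N_e$. Axiom (C) gives $\tilde\beta(f^{e-2})=\tilde\beta(0)$ for $e\gg0$.
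\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
We prove \eqref{eq:goal}. Let $\alpha\in F_n(\PP^1_A\setminus D,\bar Y\setminus D)$. Enlarging the support, we regard it as an element of the middle term of the sequence \eqref{eq:localization},
\[
F_n(\PP^1_A,\PP^1_W)\longrightarrow F_n(\PP^1_A\setminus D,\PP^1_W\setminus D)\xrightarrow{\ \partial\ }F_{n-1}(\PP^1_A,D).
\]
By Lemma~\ref{lem:residue}, we can fix $e$ with $\varphi_e^*\partial\alpha=j_e^*\partial\alpha$. By Lemma~\ref{lem:second} and (N), there is a class $\alpha'\in F_n(\PP^1_A\setminus D,\bar Y_e\setminus D)$ with
\[
\varphi_e^*\alpha'=j_e^*\alpha\qquad\text{in }F_n(N_e\setminus D,\bar Y\setminus D).
\]
We regard $\alpha'$ as an element of the middle term as well. Both $j_e$ and $\varphi_e$ are $A$-morphisms $N_e\to\PP^1_A$ under which the preimage of $D$ is $D$. So their pullbacks commute with $\partial$, and
\[
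\varphi_e^*\partial\alpha'=\partial\varphi_e^*\alpha'=\partial j_e^*\alpha=j_e^*\partial\alpha=\varphi_e^*\partial\alpha.
\]
As $\varphi_e^*$ is bijective, $\partial\alpha'=\partial\alpha$. Hence $\alpha$ and $\alpha'$ differ by the restriction of a class $\gamma\in F_n(\PP^1_A,\PP^1_W)$.

The sections $0$ and $\infty$ lie in $\PP^1_A\setminus D$. Both miss $\bar Y_e$, so $\alpha'(0)=\alpha'(\infty)=1$. The section $\infty$ also misses $\bar Y$, so $\alpha(\infty)=1$. Using (P), we conclude that
\[
\alpha(0)=\gamma(0)=\gamma(\infty)=\alpha(\infty)=1.\qedhere
\]
\end{proof}

\section{Effacement}\label{sec:effacement}

\noindent
In this section we deduce the effacement theorem from Theorem~\ref{thm:curve} by Quillen's diagonal argument \cite{Qui}.

\subsection*{Quasi-finite projections}
Projections that are quasi-finite on a given support exist Zariski-locally, as in \cite[Lem.~1]{GL}. We give a proof, since we also need to control the fibres of the closure of the image.

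\begin{lemma}\label{lem:projection}
Let $X\in\Sm_S$, let $Z\subseteq X$ be closed and let $x\in Z$ be a point over $s\in S$. Suppose that $Z_s$ has codimension at least $c\geq1$ in $X_s$. Then there are an affine open neighbourhood $U$ of $x$, an affine scheme $V\in\Sm_S$ and a smooth morphism $\pi\colon U\to V$ of relative dimension one such that
\begin{enumerate}
\item $Z\cap U$ is quasi-finite over $V$, and
\item $\pi(Z\cap U)$ lies in a closed subset $H\subseteq V$ of codimension at least $c-1$ in every fibre over $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $X$ is affine of pure relative dimension $d$. Then $\dim Z_s\leq d-c$. Replacing $x$ by a specialization, we may assume that it is closed in $X_s$. Give $Z$ a finitely presented scheme structure. Choose $t_1,\dots,t_d\in\OO_{X,x}$ whose differentials form a basis of $\Omega_{X/S}$ at $x$. This property and the values $t_i(x)$ are unchanged if we add elements of $\mm_x^2$ to the $t_i$. Let $p_i$ be the minimal polynomial of $t_i(x)$ over $\kappa(s)$.

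We first arrange, by induction on $i\leq d-c$, that the local ring
\[
Q_i:=\OO_{Z_s,x}/(p_1(t_1),\dots,p_i(t_i))
\]
has dimension at most $d-c-i$. If $\dim Q_{i-1}=0$, there is nothing to do. Otherwise choose $g\in\mm_x$ outside all minimal primes $\mathfrak q$ of $Q_{i-1}$. The powers of $g$ are pairwise distinct in each domain $Q_{i-1}/\mathfrak q$, and $p_i$ has only finitely many roots there. So for $r\gg0$ the element $p_i(t_i+g^r)$ lies in no minimal prime, and we replace $t_i$ by $t_i+g^r$.

Now $x$ is isolated in its fibre under $q:=(t_1,\dots,t_{d-c})\colon Z\to\AA^{d-c}_S$. After shrinking $X$, this map is defined everywhere and quasi-finite. Let $R$ be the local ring of $\AA^{d-c}_S$ at $q(x)$. By Zariski's main theorem, $\OO_{Z,x}$ is the localization of a finite $R$-algebra at a maximal ideal. Hence every class in $\OO_{Z,x}/\mm_x^2$ has a representative which is integral over $R$. For $d-c<j<d$, we may therefore change $t_j$ by an element of $\mm_x^2$ so that $P_j(t_j)=0$ in $\OO_{Z,x}$ for a monic polynomial $P_j$ over $R$.

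Choose an affine neighbourhood $V_0$ of $q(x)$ over which the $P_j$ are defined. Put $V:=V_0\times\AA^{c-1}$ and let $H\subseteq V$ be given by the equations $P_j(t_j)=0$. It is finite over $V_0$, so it has the required codimension. On a small affine neighbourhood $U$ of $x$, the morphism $\pi:=(t_1,\dots,t_{d-1})$ has all the stated properties.
\end{proof}

\subsection*{The effacement theorem}
For a closed subset $W$ of a neighbourhood of $x$, we denote its preimage in $\Spec(\OO_{X,x})$ again by $W$.

\begin{theorem}\label{thm:effacement}
Let $X\in\Sm_S$ and let $x\in X$ be a point over $s\in S$. Let $Z\subseteq X$ be a closed subset such that $Z_s$ has codimension at least $c\geq1$ in $X_s$. Then there are an open neighbourhood $U$ of $x$ and a closed subset $W\subseteq U$ containing $Z\cap U$, of codimension at least $c-1$ in every fibre over $S$, such that
\[
F_n(X,Z)\longrightarrow F_n(\Spec(\OO_{X,x}),W)
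\]
is trivial for every admissible $F$ and every $n\geq1$. If $S$ is noetherian and $Z$ has codimension at least $m$ in $X$, then $W$ can moreover be chosen of codimension at least $m-1$ in $U$.
\end{theorem}

\begin{proof}
If $x\notin Z$, take $U=X\setminus Z$ and $W=\emptyset$. Otherwise choose $\pi\colon U\to V$ and $H$ as in Lemma~\ref{lem:projection}, and put $W:=\pi^{-1}(H)$ and $A:=\OO_{X,x}$. The scheme $C:=\Spec(A)\times_VU$ is smooth and affine of relative dimension one over $A$, and it has the diagonal section $\delta$. The preimage $Y\subseteq C$ of $Z$ under the second projection is quasi-finite over $A$ and lies over $W$. The map in question factors as
\[
F_n(X,Z)\longrightarrow F_n(C,Y)\xrightarrow{\ \delta^*\ }F_n(\Spec(A),W),
\]
and $\delta^*$ is trivial by Theorem~\ref{thm:curve}.

If $S$ is noetherian, we may replace $H$ by the closure of $\pi(Z\cap U)$. For $z\in Z\cap U$ we have $\dim\OO_{V,\pi(z)}\geq\dim\OO_{X,z}-1\geq m-1$. Every point of $H$ is a specialization of such a point $\pi(z)$. So $H$ has codimension at least $m-1$, and by flatness so does $W$.
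\end{proof}

In the $\AA^1$-invariant case the neighbourhood on which a class dies can be chosen uniformly. The theorem then becomes a moving lemma for motivic spaces.

\begin{corollary}\label{cor:moving}
In Theorem~\ref{thm:effacement}, one can choose $U$ so that the canonical morphism
\[
S^1\wedge\bigl(U/(U\setminus W)\bigr)\longrightarrow S^1\wedge\bigl(X/(X\setminus Z)\bigr)
\]
is trivial in the pointed unstable $\AA^1$-homotopy category over $S$.
\end{corollary}

\begin{proof}
Let $F$ be the motivic localization of the target. It is admissible by Example~\ref{ex:invariant}. The identity of the target defines a class in $F_1(X,Z)$, whose image in $F_1(U,W)$ is the displayed morphism. This image is trivial in the colimit over the neighbourhoods of $x$, and hence on one of them.
\end{proof}

\section{Injectivity and Gersten complexes}\label{sec:gersten}

\noindent
In this section, let $X\in\Sm_S$, let $x\in X$ be a point over $s\in S$ and put $A:=\OO_{X,x}$. Since $X_s$ is smooth, exactly one of its generic points $\eta$ specializes to $x$. We write $A_\eta:=\OO_{X,\eta}$. After shrinking $X$, we assume that $X_s$ is irreducible.

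\subsection*{Injectivity}
The following corollary completes the proof of Theorem~\ref{intro:main}.

\begin{corollary}\label{cor:injective}
For every admissible $F$ and every $n\geq1$, the map $\pi_nF(A)\to\pi_nF(A_\eta)$ is injective. In particular, over any base and for all $i$ and $j$, the groups
\[
K_i(A),\qquad H^i_{\rm syn}(A,\ZZ/p^r(j)),\qquad H^i_{\rm mot}(A,\ZZ(j))
\]
inject into the corresponding groups of $A_\eta$.
\end{corollary}

\begin{proof}
After shrinking $X$, a class in the kernel is defined on $X$ and is trivial on a quasi-compact open neighbourhood of $\eta$. It then comes from $F_n(X,Z)$ for a closed subset $Z$ with $\eta\notin Z$. Apply Theorem~\ref{thm:effacement} with $c=1$. The examples are those of Proposition~\ref{prop:examples}.
\end{proof}

As an application, the connectivity bound of \cite{SS18} holds already on Zariski stalks.

\begin{corollary}\label{cor:connectivity}
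Let $S$ be noetherian of finite dimension and put $d:=\dim\OO_{S,s}$.
\begin{enumerate}
\item If $E$ is the $\AA^1$-localization of a connective Nisnevich sheaf of spectra on $\Sm_S$, then $E^i(A)=0$ for $i>d$.
\item If $M$ is a strictly $\AA^1$-invariant sheaf of abelian groups on $\Sm_S$, then $H^i_{\rm Nis}(A,M)=0$ for $i>d$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:injective}, it suffices to prove both statements for $A_\eta$. In case (1), it is shown in \cite[Lem.~4.9]{SS18} that a class of degree $i>d$ on a smooth $S$-scheme with non-empty fibre over $s$ vanishes on an open subset meeting this fibre. Applied to the neighbourhoods of $\eta$, this gives $E^i(A_\eta)=0$. In case (2), the ring $A_\eta$ has dimension $d$, and this bounds its Nisnevich cohomological dimension.
\end{proof}

\subsection*{The Gersten complex}
Suppose that $S$ is noetherian and that $E$ is an admissible presheaf of spectra. Let $E^i_{(c)}$ be the colimit of the groups $E^i_Z(A)$ over the closed subsets $Z\subseteq\Spec(A)$ of codimension at least $c$. Zariski excision gives the usual long exact sequences
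\begin{equation}\label{eq:coniveau}
\cdots\to E^{i}_{(c+1)}\to E^{i}_{(c)}\to\bigoplus_{\hgt y=c}E^{i}_y(A_y)\to E^{i+1}_{(c+1)}\to\cdots,
\end{equation}
see \cite{CTHK}. For fixed $i$ they define the Gersten complex $0\to E^i(A)\to G^0\to G^1\to\cdots$, where $G^c:=\bigoplus_{\hgt y=c}E^{i+c}_y(A_y)$.

\begin{theorem}\label{thm:gersten}
Put $d:=\dim\OO_{S,s}$.
\begin{enumerate}
\item The Gersten complex is exact at $G^c$ for every $c>d$.
\item Suppose that $\OO_{S,s}$ is a discrete valuation ring. Let $K$ be the fraction field of $A$ and put $N^i(A):=\ker(E^i(A)\to E^i(K))$. Then the complex is also exact at $G^0=E^i(K)$. Its cohomology is $N^i(A)$ at $E^i(A)$ and $N^{i+1}(A)$ at $G^1$, and $N^*(A)\to N^*(A_\eta)$ is injective.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $c\geq d$. After shrinking $X$, a class in $E^*_{(c+1)}$ is defined on $X$ with support in a closed subset $Z$ of codimension at least $c+1$. Since $\dim A_\eta=d$, we have $\eta\notin Z$. By the last assertion of Theorem~\ref{thm:effacement}, the class dies in $E^*_{(c)}$. So \eqref{eq:coniveau} breaks into short exact sequences
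\[
0\to E^{i+c}_{(c)}\to G^c\to E^{i+c+1}_{(c+1)}\to0\qquad(c\geq d).
\]
Splicing them gives (1).

For $d=1$, the same sequences identify $E^{i+1}_{(1)}$ with the kernel of $G^1\to G^2$. The sequence \eqref{eq:coniveau} for $c=0$ yields an exact sequence
\[
0\to N^i(A)\to E^i(A)\to E^i(K)\to E^{i+1}_{(1)}\to N^{i+1}(A)\to0.
\]
This computes the remaining cohomology groups. The injectivity follows from Corollary~\ref{cor:injective}.
\end{proof}

Theorem~\ref{intro:gersten} is the case of a discrete valuation ring.

\begin{remark}
The condition on $A_\eta$ in Theorem~\ref{intro:gersten} cannot be omitted. For example, let $E(X)$ be the Nisnevich cohomology of the special fibre of $X$ with coefficients in $\ZZ$. This theory is admissible by Example~\ref{ex:invariant}, and $E^0(A)=\ZZ$ while $E^0(K)=0$.
\end{remark}

\begin{thebibliography}{AMMN22}

\bibitem[AMMN22]{AMMN} B.~Antieau, A.~Mathew, M.~Morrow and T.~Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. \textbf{171} (2022).

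\bibitem[Ban24]{Ban} J.~Banecki, \emph{Retract rational varieties are uniformly retract rational}, arXiv:2411.17892.

\bibitem[BEM25]{BEM} T.~Bachmann, E.~Elmanto and M.~Morrow, \emph{$\AA^1$-invariant motivic cohomology of schemes}, preprint (2025).

\bibitem[BK25]{BK} T.~Bouis and A.~Kundu, \emph{Beilinson--Lichtenbaum phenomenon for motivic cohomology}, preprint (2025).

\bibitem[BL22]{BL} B.~Bhatt and J.~Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.

\bibitem[BM21]{BM} B.~Bhatt and A.~Mathew, \emph{The arc-topology}, Duke Math. J. \textbf{170} (2021).

\bibitem[BO74]{BO} S.~Bloch and A.~Ogus, \emph{Gersten's conjecture and the homology of schemes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974).

\bibitem[Bou24]{Bou1} T.~Bouis, \emph{Motivic cohomology of mixed characteristic schemes}, preprint (2024).

\bibitem[Bou25]{Bou2} T.~Bouis, \emph{Weibel vanishing and the projective bundle formula for mixed characteristic motivic cohomology}, preprint (2025).

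\bibitem[CTHK97]{CTHK} J.-L.~Colliot-Th\'el\`ene, R.~Hoobler and B.~Kahn, \emph{The Bloch--Ogus--Gabber theorem}, Algebraic $K$-theory (Toronto, 1996), Fields Inst. Commun. \textbf{16} (1997).

\bibitem[DHKY21]{DHKY} N.~Deshmukh, A.~Hogadi, G.~Kulkarni and S.~Yadav, \emph{Gabber's presentation lemma over noetherian domains}, J. Algebra \textbf{569} (2021).

\bibitem[DK{\O}24]{DKO} A.~Druzhinin, H.~Kolderup and P.~A.~{\O}stv{\ae}r, \emph{Cousin complexes in motivic homotopy theory}, preprint (2024).

\bibitem[DKY22]{DKY} N.~Deshmukh, G.~Kulkarni and S.~Yadav, \emph{A Nisnevich local Bloch--Ogus theorem over a general base}, J. Pure Appl. Algebra \textbf{226} (2022).

\bibitem[EHIK21]{EHIK} E.~Elmanto, M.~Hoyois, R.~Iwasa and S.~Kelly, \emph{Cdh descent, cdarc descent, and Milnor excision}, Math. Ann. \textbf{379} (2021).

\bibitem[EM23]{EM} E.~Elmanto and M.~Morrow, \emph{Motivic cohomology of equicharacteristic schemes}, preprint (2023).

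\bibitem[Gab94]{Gab} O.~Gabber, \emph{Gersten's conjecture for some complexes of vanishing cycles}, Manuscripta Math. \textbf{85} (1994).

\bibitem[Gei04]{Gei} T.~Geisser, \emph{Motivic cohomology over Dedekind rings}, Math. Z. \textbf{248} (2004).

\bibitem[GL87]{GL} H.~Gillet and M.~Levine, \emph{The relative form of Gersten's conjecture over a discrete valuation ring: the smooth case}, J. Pure Appl. Algebra \textbf{46} (1987).

\bibitem[Liu26]{Liu} F.~Liu, \emph{The unramified Grothendieck--Serre conjecture}, arXiv:2609.20015.

\bibitem[Pan22]{Pan} I.~Panin, \emph{Moving lemmas in mixed characteristic and applications}, preprint (2022).

\bibitem[Qui73]{Qui} D.~Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. \textbf{341}, Springer, 1973.

\bibitem[SS18]{SS18} J.~Schmidt and F.~Strunk, \emph{Stable $\AA^1$-connectivity over Dedekind schemes}, Ann. K-Theory \textbf{3} (2018).

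\bibitem[SS23]{SS23} J.~Schmidt and F.~Strunk, \emph{A Bloch--Ogus theorem for henselian local rings in mixed characteristic}, Math. Z. \textbf{303} (2023).

\bibitem[TT90]{TT} R.~W.~Thomason and T.~Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived categories}, The Grothendieck Festschrift III, Birkh\"auser, 1990.

\bibitem[Vor79]{Vor} T.~Vorst, \emph{Localization of the $K$-theory of polynomial extensions}, Math. Ann. \textbf{244} (1979).

\end{thebibliography}

\end{document}
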